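\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Hm}{\mathbb{H}^m}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\begin{document}
\title[A geometric PDE in CR geometry with boundary]{Liouville theorems and a priori bounds for a geometric PDE in CR geometry with convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $-\Delta_bu=u^q$ on domains in the Heisenberg group, with zero boundary values. We prove that a half-space which is not vertical carries no positive solution for any exponent up to and including the CR Yamabe exponent. No growth, integrability or symmetry is assumed. On bounded domains we prove the Gidas--Spruck a priori bound in the whole subcritical range when the boundary is convex in the sense of contact topology. In dimension three a generic domain has this property. We close with some open problems.
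\end{abstract}
\maketitle

\section{Introduction}

On $\mathbb{R}^n$ the equation $-\Delta u=u^q$ with $q=(n+2)/(n-2)$ describes the conformal metrics of constant positive scalar curvature. Gidas and Spruck proved two theorems about it. For $1<q<(n+2)/(n-2)$ there is no positive entire solution \cite{GS1}. For $1<q\leq(n+2)/(n-2)$ there is no positive solution on a half-space which vanishes on the boundary \cite{GS2}. Together these give a priori bounds for subcritical Dirichlet problems. The first theorem rests on an identity of Obata type and the second on the method of moving planes.

In CR geometry the flat model is the Heisenberg group $\Hm=\mathbb{C}^m\times\mathbb{R}$, with coordinates $\xi=(z,t)$, $z=x+iy$, and homogeneous dimension $Q=2m+2$. We write
\[
X_j=\partial_{x_j}+2y_j\partial_t,\quad Y_j=\partial_{y_j}-2x_j\partial_t,\quad T=\partial_t,\quad \Delta_b=\sum_j\left(X_j^2+Y_j^2\right).
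\]
The CR Yamabe exponent is $(m+2)/m=(Q+2)/(Q-2)$, and Obata's identity is replaced by that of Jerison and Lee \cite{JL}. Wang \cite{W} extended their identity to closed torsion-free pseudohermitian manifolds and proved a uniqueness theorem under a Ricci lower bound. His conjecture for subcritical exponents was proved by Ma, Ou and Wu \cite{MOW}. On the whole group the answer is now complete.

\begin{theorem}\label{entire}
(\cite{MO,CLMR,Li,LLM}) Let $1<q\leq(m+2)/m$ and let $u>0$ be a $C^2$ solution of $-\Delta_bu=u^q$ on $\Hm$. Then $q=(m+2)/m$ and, up to a left translation and a scaling,
\[
u=c_m\left|1+|z|^2+it\right|^{-m}.
\]
\end{theorem}

The subcritical part is due to Ma and Ou. The critical part is due to Jerison and Lee for finite energy. In general it is due to Catino, Li, Monticelli and Roncoroni for $m=1$, and to the recent preprints of J.~Li and of Li, Liu and Ma for $m\geq2$. We call these solutions bubbles.

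Much less is known in the presence of a boundary. The Riemannian theorem in \cite{W} allows a convex boundary, while its CR counterpart does not. For Dirichlet data the boundary terms in the Jerison--Lee identity diverge, and moving planes apply only to solutions with extra symmetry \cite{BP}. Birindelli, Capuzzo Dolcetta and Cutr\`{\i} \cite{BCC1} excluded positive supersolutions on $\{t>0\}$ for $q\leq(Q+2)/Q$, and on $\{x_1>0\}$ for $q\leq(Q+1)/(Q-1)$. They obtained a priori bounds in a correspondingly small range \cite{BCC2}. At the critical exponent, Lanconelli and Uguzzoni \cite{LU,U} excluded solutions of finite energy. As far as we know, there has been no unconditional result which reaches the critical exponent.

We call a half-space \emph{vertical} if its boundary is parallel to the $t$-axis.

\begin{theorem}\label{liouville}
Let $m\geq1$ and $1<q\leq(m+2)/m$. Let $\Omega\subset\Hm$ be a half-space which is not vertical, or a domain $\{t>\beta|z|^2\}$ with $\beta\in\mathbb{R}$. If $u\in C^2(\Omega)\cap C(\overline\Omega)$ is nonnegative and
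\[
-\Delta_bu=u^q\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\]
then $u\equiv0$.
\end{theorem}

The Cayley transform maps $\{t>0\}$ onto a hemisphere of $\mathbb{S}^{2m+1}$. So the critical case excludes positive solutions of the CR Yamabe equation on the hemisphere with zero boundary values, however singular they may be at the image of infinity.

For bounded domains the relevant notion of convexity comes from contact topology. Following Giroux \cite{G}, a hypersurface is \emph{convex} if some contact vector field is transverse to it. This condition does not involve the metric.

\begin{theorem}\label{apriori}
Let $\Omega\subset\Hm$ be a smooth bounded domain with convex boundary and let $1<q<(m+2)/m$. Suppose $f\in C^1(\overline\Omega\times[0,\infty))$ satisfies
\begin{equation}\label{hyp}
\lim_{s\to\infty}s^{-q}f(\xi,s)=K(\xi)>0\ \text{ uniformly on }\overline\Omega,\qquad|\partial_\xi f|\leq C(1+s^q).
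\end{equation}
Then there is a constant $C(\Omega,f)$ such that every nonnegative solution $u\in C^2(\Omega)\cap C(\overline\Omega)$ of
\begin{equation}\label{dir}
-\Delta_bu=f(\xi,u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega
\end{equation}
satisfies $\sup u\leq C(\Omega,f)$.
\end{theorem}

This covers the equation $-\Delta_bu+\lambda u=u^q$ of \cite{W} for every $\lambda$. No condition is imposed at the characteristic points beyond convexity of the boundary.

The generator of the dilations is a contact vector field, so strictly starshaped domains have convex boundary. Convexity is also an open condition. Every closed surface in a contact $3$-manifold is a $C^\infty$ limit of convex ones \cite{G}, and in higher dimensions the same is true for $C^0$ limits \cite{HH}. This gives the following.

\begin{corollary}
The conclusion of Theorem \ref{apriori} holds for a $C^\infty$ open and dense set of smooth bounded domains in $\mathbb{H}^1$, and for a $C^0$ dense set in every $\Hm$.
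\end{corollary}

The proofs use no reflections, and Theorem \ref{apriori} is not obtained by blowing up at the boundary. Deforming the solution along a contact vector field bounds the flux through the boundary by the energy. Conversely, the energy in a thin boundary layer is bounded by a small multiple of the flux. The layer can therefore be absorbed, and Theorem \ref{entire} takes care of the interior. The method does not reach vertical half-spaces, and that case remains open.

Several ingredients have classical origins. Pohozaev identities were used for a priori bounds in \cite{FLN}, where the boundary is treated by moving planes. They were brought to $\Hm$ in \cite{GL}. The $L^2$ bound for the flux is in the spirit of \cite{JK}, and deriving it from a one-sided deformation is in the spirit of \cite{Sa}. The interior estimates follow \cite{PQS} in the subcritical case. In the critical case they follow Schoen's blow-up analysis as developed in \cite{LZ,DH}; see \cite{QTW} for the CR setting.

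Section 2 explains the argument in Euclidean space. Section 3 contains the boundary estimates and Section 4 the interior ones. The two theorems are proved in Section 5, and Section 6 lists some open problems.

\section{The Euclidean case}

This section is only a guide and is not used later. Let $u>0$ solve $-\Delta u=u^q$, with $q$ subcritical, in a smooth bounded domain $\Omega\subset\mathbb{R}^n$, and let $u=0$ on $\partial\Omega$. Let $E=\int(|\nabla u|^2+u^{q+1})$ and let $d$ be the distance to the boundary. The Rellich identity for a vector field $V$ transverse to $\partial\Omega$ gives
\[
\int_{\partial\Omega}|\nabla u|^2\leq CE.
\]
The Liouville theorem on $\mathbb{R}^n$ gives $u^{q-1}\leq Cd^{-2}$, so Harnack's inequality holds on balls of radius $d/2$. By the Hopf lemma, $|\nabla u|\geq cu(x)/d(x)$ at boundary points within $2d(x)$ of $x$. Hence the energy in $\{h\leq d<2h\}$ is at most $Ch\int_{\partial\Omega}|\nabla u|^2$. Summing over dyadic $h<\delta$ gives $E\leq C_\delta+C\delta E$, which bounds $E$.

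On $\Hm$ the first step fails for a general $V$. The commutators $[V,X_j]$ and $[V,Y_j]$ have a $T$ component, which produces the term $\int|Tu||\nabla_bu|$. Since $T$ counts as two derivatives, at distance $h$ from the boundary this is $1/h$ times the energy, which is as large as the boundary term. The commutators are horizontal exactly when $V$ is a contact vector field.

\section{Contact vector fields and the boundary flux}

The group law is $(z,t)(z',t')=(z+z',t+t'+2\operatorname{Im}z\cdot\overline{z'})$. The dilations are $r\cdot(z,t)=(rz,r^2t)$, and $Z$ is their generator. We use the gauge $|\xi|=(|z|^4+t^2)^{1/4}$, the metric $d(\xi,\eta)=|\eta^{-1}\xi|$, its balls $B(\xi,r)$, and $B_r=B(0,r)$. The horizontal gradient is $\nabla_b$, and $\nabla_b^2$ is the matrix of all second horizontal derivatives. We have $[X_j,Y_j]=-4T$ and $|\nabla_b|\xi||=|z|/|\xi|$. The fundamental solution of $-\Delta_b$ is $\Gamma=c|\xi|^{2-Q}$.

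We freely use interior estimates and the Sobolev inequality \cite{FS}, and the maximum principles \cite{BLU}. If $v>0$ and $|\Delta_bv|\leq\Lambda r^{-2}v$ on $B(\xi,2r)$, then the inequalities of Harnack \cite{CGL} and Caccioppoli give
\begin{equation}\label{harnack}
\sup_{B(\xi,r)}v\leq C\inf_{B(\xi,r)}v,\qquad\int_{B(\xi,r/2)}|\nabla_bv|^2\leq Cr^{Q-2}\sup_{B(\xi,r)}v^2,
\end{equation}
with $C=C(m,\Lambda)$.

The contact vector fields are the fields
\[
V_\phi=\phi T+\frac14\sum_j\left((X_j\phi)Y_j-(Y_j\phi)X_j\right).
\]
Direct calculation shows that $[V_\phi,X_j]$ and $[V_\phi,Y_j]$ are horizontal, with coefficients bounded by $C|\nabla_b^2\phi|$. Also $\operatorname{div}V_\phi=(m+1)T\phi$ is bounded by $C|\nabla_b^2\phi|$. For example $V_1=T$ and $V_{2t}=Z$.

Throughout this section $\Omega=\{\rho>0\}$, where $\rho$ is smooth and $d\rho\neq0$ on $\{\rho=0\}$. The domain may be unbounded, and $d(\xi)=\dist(\xi,\partial\Omega)$. We assume that $f$ is $C^1$ and
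\[
-A\leq f(\xi,s)\leq A(1+s^q).
\]
We put $F(\xi,s)=\int_0^sf$. Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be a nonnegative solution of (\ref{dir}), extended by zero.

Testing with $\chi^2(u-\tau)_+$, where $\chi$ is a cutoff, and letting $\tau\to0$ shows that $\nabla_bu\in L^2_{loc}(\Hm)$. The same truncation shows that
\begin{equation}\label{weak}
\int\langle\nabla_bu,\nabla_bw\rangle=\int_\Omega f(\xi,u)w
\end{equation}
whenever $w$ is continuous, compactly supported, zero outside $\Omega$, and $\nabla_bw\in L^2$.

Solutions need not be smooth at characteristic points. We therefore define the \emph{flux} in a bounded open set $U$ by
\[
\B(U)=\limsup_{s\to0^+}\frac1s\int_{U\cap\{0<\rho<s\}}|\nabla_bu|^2.
\]

\begin{lemma}\label{flux}
Let $\phi\in C_c^\infty(\Hm)$ and $V=V_\phi$. Suppose $V\rho\geq0$ on $\partial\Omega$ and $V\rho\geq1$ on $\partial\Omega\cap\overline U$. Then
\[
\B(U)\leq C(m)\int_\Omega\left[|\nabla_b^2\phi|\left(|\nabla_bu|^2+|F|\right)+|V_\xi F|\right].
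\]
Here $F$ is evaluated at $(\xi,u(\xi))$, and $V_\xi$ acts on its first variable.
\end{lemma}

\begin{proof}
Let $\Phi_s$ be the flow of $V$. Since $V\rho\geq-C|\rho|$, we have $\Phi_s(\Omega)\subset\Omega$ for $s\geq0$. Put $u_s=u\circ\Phi_{-s}$ and $w_s=u_s-u$. The flow preserves the horizontal distribution, so $w_s$ is admissible in (\ref{weak}).

We claim that $\|w_s\|_{L^2}^2=o(s)$. For functions supported in a fixed compact set, the map $v\mapsto v\circ\Phi_{-s}-v$ has norm $O(1)$ from $L^2$ to $L^2$, and norm $O(s)$ from the ordinary Sobolev space $H^1$ to $L^2$. By interpolation it has norm $O(s^{1/2})$ on $H^{1/2}$. By density each fixed $v\in H^{1/2}$ gives $o(s^{1/2})$. Finally $u\in H^{1/2}_{loc}$ by the basic subelliptic estimate, and the claim follows.

Let $I(v)=\int_{\Omega\cap\operatorname{supp}\phi}\left(\frac12|\nabla_bv|^2-F(\xi,v)\right)$. Since $u$ is locally bounded and $f$ is $C^1$, (\ref{weak}) gives
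\[
I(u_s)-I(u)=\frac12\int|\nabla_bw_s|^2+O\left(\|w_s\|^2_{L^2}\right).
\]
On the other hand, change variables by $\Phi_s$ in $I(u_s)$. The field $X_j$ is replaced by the horizontal field $\Phi_s^*X_j=X_j+s[V,X_j]+O(s^2)$, and likewise for $Y_j$. The Jacobian is $1+s\operatorname{div}V+O(s^2)$. Therefore
\[
\limsup_{s\to0^+}\frac1s\int|\nabla_bw_s|^2\leq C\int_\Omega\left[|\nabla_b^2\phi|\left(|\nabla_bu|^2+|F|\right)+|V_\xi F|\right].
\]
For small $s$ the set $U\cap\{0<\rho<s/2\}$ is disjoint from $\Phi_s(\Omega)$. On this set $w_s=-u$, which proves the lemma.
\end{proof}

We turn to estimates in the other direction. Let $d\sigma$ be the Euclidean area measure of $\partial\Omega$ divided by the Euclidean length of $d\rho$.

\begin{lemma}\label{green}
For $\zeta\in C_c^2(U)$,
\[
\int_\Omega\left(u\Delta_b\zeta+f(\xi,u)\zeta\right)\leq\B(U)^{1/2}\left(\int_{\partial\Omega}\zeta^2|\nabla_b\rho|^2d\sigma\right)^{1/2},
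\]
provided $\B(U)<\infty$.
\end{lemma}

\begin{proof}
Take $w=\zeta\min(\rho_+/s,1)$ in (\ref{weak}) and let $s\to0$. We find that the left side equals
\[
\lim_{s\to0}\frac1s\int_{\{0<\rho<s\}}\zeta\langle\nabla_bu,\nabla_b\rho\rangle.
\]
Now use the Cauchy--Schwarz inequality and the coarea formula.
\end{proof}

In the next two lemmas we work in a fixed ball $B_{R_0}$. The constants may depend on $R_0$ and $\rho$.

\begin{lemma}\label{barrier}
There is $h_0\in(0,1]$ with the following property. Let $\xi\in\Omega\cap B_{R_0}$ and $h\leq d(\xi)<2h$, where $h\leq h_0$. Then there is $\zeta\in C_c^2(B(\xi,9h))$ with $0\leq\zeta\leq C$, $\zeta>0$ on $B(\xi,h)$ and $\Delta_b\zeta\geq0$ on $\Omega$, such that for $0<\varepsilon\leq1$
\[
\int_{B(\xi,\varepsilon h)}\Delta_b\zeta\geq c(\varepsilon)h^{Q-2},\qquad\int_{\partial\Omega}\zeta^2|\nabla_b\rho|^2d\sigma\leq Ch^{Q-1}.
\]
\end{lemma}

\begin{proof}
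Let $\eta\in\partial\Omega$ be a nearest point to $\xi$. We first find a ball outside $\Omega$ near $\eta$. For $(z,t)\in B_1$, Taylor's formula gives
\[
\rho\left(\eta\,(hz,h^2t)\right)=h\langle\nabla_b\rho(\eta),z\rangle+h^2\,t\,T\rho(\eta)+O(h^2|z|^2+h^3).
\]
Fix a small $\tau$, and consider the points of $B_1$ with
\[
|z|\leq\tau,\qquad\langle\nabla_b\rho(\eta),z\rangle\leq-\frac\tau2|\nabla_b\rho(\eta)|,\qquad t\,T\rho(\eta)\leq-\frac12|T\rho(\eta)|.
\]
They contain a ball whose radius depends only on $\tau$. For $h\leq\tau$, the right side of Taylor's formula is at most
\[
h^2\left[-\tfrac12\left(|\nabla_b\rho(\eta)|+|T\rho(\eta)|\right)+C(\tau^2+h)\right]
\]
at these points. This is negative if $\tau$ and $h_0$ are small. Hence $B(\eta,h)\setminus\Omega$ contains a ball $B(\xi^*,c_0h)$, and $d(\xi,\xi^*)<3h$.

Choose a $C^2$ function $g\geq0$ which is constant near $0$ and equals $(r^{2-Q}-5^{2-Q})_+^3$ for $r\geq c_0$. Put $\zeta=g(d(\cdot,\xi^*)/h)$.On $\Omega$, $\zeta$ is a convex function of the harmonic function $d(\cdot,\xi^*)^{2-Q}$. So $\Delta_b\zeta\geq0$ there. On $B(\xi,h)\subset B(\xi^*,4h)$ we have $\Delta_b\zeta\geq ch^{-4}|z-z^*|^2$. The ball $B(\xi,\varepsilon h)$ projects to a measure on $\mathbb{C}^m$ which is radial about the $z$ coordinate of $\xi$. Thus the integral of $|z-z^*|^2$ over this ball is at least $c(\varepsilon h)^{Q+2}$, and the first estimate follows.

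For the second estimate, the divergence theorem gives
\[
\int_{\partial\Omega}\zeta^2|\nabla_b\rho|^2d\sigma=-\int_\Omega\left(\zeta^2\Delta_b\rho+2\zeta\langle\nabla_b\zeta,\nabla_b\rho\rangle\right)\leq Ch^{Q-1}.\qedhere
\]
\end{proof}

We write $e(u)=|\nabla_bu|^2+u^{q+1}$ and $N=2+4/(q-1)$.

\begin{lemma}\label{layer}
Let $\Lambda>0$ and $0<\varepsilon\leq1/8$. Let $G\subset\Omega\cap B_{R_0}$ be a measurable set such that
\begin{equation}\label{good}
u^{q-1}\leq\Lambda d(\xi)^{-2}\ \text{ on }B(\xi,4\varepsilon d(\xi))\ \text{ for every }\xi\in G.
\end{equation}
Let $0<\delta\leq h_0$. Suppose $U$ contains $B(\xi,9d(\xi))$ for every $\xi\in G$ with $d(\xi)<\delta$. Then
\[
\int_Ge(u)\leq C\delta\,\B(U)+C\delta^{-N},
\]
where $C$ depends only on $m,q,A,\rho,R_0,\Lambda,\varepsilon$.
\end{lemma}

\begin{proof}
We may assume $\B(U)<\infty$. For $h=2^{-k}\delta$, $k\geq1$, let $G_h=G\cap\{h\leq d<2h\}$. Choose a maximal $\varepsilon h$-separated set $\{\xi_i\}$ in $G_h$. It has at most $Ch^{-Q}$ points, and the balls $B(\xi_i,9h)$ have bounded overlap. Put
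\[
a_i=\inf_{B(\xi_i,\varepsilon h)}u,\qquad J=h^{Q-2}\sum_ia_i^2.
\]
Let $\zeta_i$ be the function given by Lemma \ref{barrier} for $\xi_i$, and apply Lemma \ref{green} to $\zeta=\sum a_i\zeta_i$. Since $f\geq-A$,
\[
cJ-Ch^Q\sum_ia_i\leq C\,\B(U)^{1/2}(hJ)^{1/2}.
\]
By the Cauchy--Schwarz inequality, $h^Q\sum a_i\leq ChJ^{1/2}$. Hence
\[
J\leq C\left(h\B(U)+h^2\right).
\]

By (\ref{good}), $v=u+h^2$ satisfies $|\Delta_bv|\leq Ch^{-2}v$ on $B(\xi_i,4\varepsilon h)$. Also $u^{q+1}\leq Ch^{-2}u^2$ there. So (\ref{harnack}) gives
\[
\int_{B(\xi_i,\varepsilon h)}e(u)\leq Ch^{Q-2}(a_i^2+h^4).
\]
These balls cover $G_h$, and therefore $\int_{G_h}e(u)\leq C(h\B(U)+h^2)$. Summing over $k$ bounds the integral over $G\cap\{d<\delta\}$ by $C\delta\B(U)+C$.

The rest of $G$ is covered by $C\delta^{-Q}$ balls of radius $\varepsilon\delta$ with centers in $G\cap\{d\geq\delta\}$. By (\ref{good}) and (\ref{harnack}), each contributes at most $C\delta^{Q-N}$.
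\end{proof}

\section{Interior estimates}

In this section $O$ is a bounded open set, $u\in C^2(O)\cap C(\overline O)$, and no boundary condition is imposed.

\begin{lemma}\label{sub}
Let $1<q<(m+2)/m$ and let $f$ satisfy (\ref{hyp}) on the closure of a bounded domain containing $O$. If $u\geq0$ and $-\Delta_bu=f(\xi,u)$ in $O$, then
\[
u\leq C\dist(\cdot,\partial O)^{-2/(q-1)},
\]
where $C$ is independent of $u$ and $O$.
\end{lemma}

\begin{proof}
Otherwise there are $u_j$ and $O_j$ such that the maximum of $\dist(\cdot,\partial O_j)^{2/(q-1)}u_j$ tends to infinity. Let it be attained at $\xi_j$. Put $r_j=\dist(\xi_j,\partial O_j)$ and $\lambda_j=u_j(\xi_j)^{-(q-1)/2}$. Then $r_j/\lambda_j\to\infty$ and $\lambda_j\to0$.

The functions $v_j(\eta)=u_j(\xi_j(\lambda_j\cdot\eta))/u_j(\xi_j)$ are bounded by $2^{2/(q-1)}$ on $B_{r_j/2\lambda_j}$. A subsequence converges locally uniformly to an entire solution of $-\Delta_bv=K_0v^q$, with a constant $K_0>0$, $v\geq0$ and $v(0)=1$. By the strong maximum principle $v$ is positive, and hence smooth. This contradicts Theorem \ref{entire}.
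\end{proof}

For the rest of this section $q=(m+2)/m$, so that $2/(q-1)=m$ and $Q-2=2m$. The estimate of Lemma \ref{sub} now fails because of the bubbles. We show that it fails only near a set of well separated points.

\begin{lemma}\label{poho}
Let $\Sigma\ni0$ be a closed discrete set. Let $H>0$ satisfy $\Delta_bH=0$ on $\Hm\setminus\Sigma$ and be unbounded near $0$. Suppose $H$ is the limit in $C^1_{loc}(B_r\setminus\{0\})$ of positive solutions of $-\Delta_bH_j=\varepsilon_jH_j^q$ on the whole ball $B_r$, where $\varepsilon_j\to0$. Then $H$ is a multiple of $\Gamma$.
\end{lemma}

\begin{proof}
By the B\^ocher and Riesz theorems \cite{BLU}, $H=a\Gamma+H'$. Here $a>0$, and $H'\geq0$ is superharmonic on $\Hm$ and harmonic near $0$. If $-\Delta_bw=\varepsilon w^q$, the vector field
\[
(Zw+mw)\nabla_bw-\left(\frac12|\nabla_bw|^2-\frac{\varepsilon}{q+1}w^{q+1}\right)Z
\]
is divergence free. This follows from $[X_j,Z]=X_j$, $[Y_j,Z]=Y_j$ and $Q/(q+1)=m$.

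Let $\chi\in C_c^\infty(B_1)$ be equal to $1$ near $0$, and put $\chi_s(\xi)=\chi(s^{-1}\cdot\xi)$ for small $s$. Test the identity for $w=H_j$ with $\chi_s$ and pass to the limit:
\[
\int\left[(ZH+mH)\langle\nabla_bH,\nabla_b\chi_s\rangle-\frac12|\nabla_bH|^2Z\chi_s\right]=0.
\]
By homogeneity, and since $\int\langle\nabla_b\Gamma,\nabla_b\chi_s\rangle=1$, the left side equals
\[
c'a^2s^{2-Q}+maH'(0)+O(s)
\]
for some constant $c'$. Letting $s\to0$ gives first $c'=0$ and then $H'(0)=0$. By the strong maximum principle $H'\equiv0$.
\end{proof}

\begin{lemma}\label{crit}
There are constants $C$ and $\kappa\in(0,1/8]$, depending only on $m$, with the following property. If $u>0$ and $-\Delta_bu=u^{(m+2)/m}$ in $O$, then there is a finite set $S\subset O$ such that
\begin{gather}
u\leq C\dist(\cdot,S\cup\partial O)^{-m}\quad\text{in }O\setminus S,\label{c1}\\
d(p,p')\geq\kappa\dist(p,\partial O)\quad\text{for distinct }p,p'\in S.\label{c2}
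\end{gather}
\end{lemma}

\begin{proof}
We first select $S$. The set of critical points $\xi$ of $u$ with $\dist(\xi,\partial O)^mu(\xi)\geq1$ is compact. Given $p_1,\dots,p_k$, let $p_{k+1}$ maximize $u$ among the points $\xi$ of this set which satisfy $d(\xi,p_i)^mu(\xi)\geq1$ for all $i\leq k$. Since $u$ and $O$ are bounded, the process stops. The resulting set $S$, which may be empty, satisfies
\begin{gather}
d(p,p')^mu(p)\geq1\quad\text{for distinct }p,p'\in S,\label{s1}\\
\dist(\xi,S\cup\partial O)^mu(\xi)\leq1\quad\text{at every critical point }\xi.\label{s2}
\end{gather}

Suppose (\ref{c1}) fails for every $C$. Rescale at a maximum point of $\dist(\cdot,S\cup\partial O)^mu$ as in Lemma \ref{sub}. By Theorem \ref{entire} the limit is a bubble. A bubble has a strict maximum, so the rescaled functions have critical points nearby. These violate (\ref{s2}), and (\ref{c1}) is proved.

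Suppose (\ref{c2}) fails for every $\kappa$. Then there is a sequence of solutions along which
\[
\max_{p\in S}\frac{\dist(p,\partial O)}{\dist(p,S\setminus\{p\})}\to\infty.
\]
Translate a maximizing point to $0$, and rescale so that its distance to the rest of $S$ is $1$. We obtain solutions $v_j$ and sets $S_j$ in domains which exhaust $\Hm$. By maximality, distinct points of $S_j$ in any fixed ball are at distance at least $1-o(1)$.

After passing to a subsequence, $S_j$ converges locally to a $1$-separated set $\Sigma$ which contains $0$ and a point $p'$ with $|p'|=1$. For $p\in\Sigma$, let $p_j\in S_j$ converge to $p$. By (\ref{s1}),
\begin{equation}\label{lower}
\liminf v_j(p_j)>0.
\end{equation}
By (\ref{c1}) and (\ref{harnack}), the $v_j$ satisfy a uniform Harnack inequality on compact subsets of the connected set $\Hm\setminus\Sigma$. The same holds, uniformly in $r\leq1/4$, on the spheres $\partial B(p_j,r)$.

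If the $v_j$ were locally bounded, they would converge along a subsequence to a bubble with two critical points $0$ and $p'$. A bubble has only one. So we may assume that for some $p\in\Sigma$,
\begin{equation}\label{blow}
\lambda_j^{-m}:=\max_{\overline{B(p_j,1/4)}}v_j\to\infty.
\end{equation}
By (\ref{c1}) the maximum is attained within $C\lambda_j$ of $p_j$. Hence $v_j$, rescaled by $\lambda_j$ about $p_j$, converges along a subsequence to a bubble. Put
\[
\omega_j(r)=r^m\min_{\partial B(p_j,r)}v_j,
\]
and let $r_j$ minimize $\omega_j$ on $[\lambda_j,1/4]$. A bubble is positive and decays like $|\xi|^{-2m}$. It follows that $\omega_j(r_j)\to0$ and $r_j/\lambda_j\to\infty$.

We claim that $r_j$ stays away from $0$. Otherwise consider
\[
H_j(\eta)=\frac{v_j(p_j(r_j\cdot\eta))}{\min_{\partial B(p_j,r_j)}v_j},\qquad-\Delta_bH_j=\omega_j(r_j)^{2/m}H_j^q.
\]
By Harnack's inequality a subsequence converges to a harmonic function $H$ on $\Hm\setminus\{0\}$. The minimality of $\omega_j(r_j)$ gives $H\geq|\eta|^{-m}$ everywhere. So $H$ is unbounded near $0$ and is not a multiple of $\Gamma$. This contradicts Lemma \ref{poho}.

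The claim and Harnack's inequality show that $v_j\to0$ locally uniformly on $\Hm\setminus\Sigma$. Then (\ref{blow}) holds at every point of $\Sigma$. Indeed, if a subsequence were bounded near $p$, Harnack's inequality across $p$ would contradict (\ref{lower}). So the above discussion applies at both $0$ and $p'$.

Fix $\xi_0\notin\Sigma$. A subsequence of $v_j/v_j(\xi_0)$ converges to a positive harmonic function $H$ on $\Hm\setminus\Sigma$. For $p\in\{0,p'\}$ and fixed $r<1/4$, we have $\omega_j(r)\geq\omega_j(r_j)\geq cv_j(\xi_0)$ for large $j$. Therefore $H\geq c\,d(\cdot,p)^{-m}$ near $p$. Thus $H$ is singular at both $0$ and $p'$, which again contradicts Lemma \ref{poho}.
\end{proof}

\section{Absorbing the boundary layer}

\begin{proof}[Proof of Theorem \ref{apriori}]
Take $\rho$ to be a defining function of $\Omega$. By (\ref{hyp}), $f$ satisfies the assumptions of Section 3. A contact vector field transverse to $\partial\Omega$ has the form $V_\phi$. We cut off $\phi$ near each component of $\partial\Omega$ and multiply each piece by a suitable constant. This gives $\phi\in C_c^\infty(\Hm)$ with $V_\phi\rho\geq1$ on $\partial\Omega$.

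Let $U$ be a large ball and $E=\int_\Omega e(u)<\infty$. By Lemma \ref{flux} and (\ref{hyp}),
\[
\B(U)\leq C(E+1).
\]
By Lemma \ref{sub}, condition (\ref{good}) holds for $G=\Omega$ and $\varepsilon=1/8$. Lemma \ref{layer} gives
\[
E\leq C\delta(E+1)+C\delta^{-N}.
\]
Taking $\delta$ small, we obtain $E\leq C$. So $u$ is bounded in $L^{2^*}$, where $2^*=2Q/(Q-2)$.

Since $q$ is subcritical, we can choose $r$ with
\[
\max\left\{\frac Q2,\frac{2^*}q\right\}<r<\frac{2^*}{q-1}.
\]
By the maximum principle, $u$ is at most the $\Gamma$-potential of $A(1+u^q)1_\Omega$. H\"older's inequality then gives
\[
\sup u\leq C\|1+u^q\|_{L^r(\Omega)}\leq C\left(1+(\sup u)^{q-2^*/r}\right).
\]
As $q-2^*/r<1$, this bounds $\sup u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Left translations and the isometry $(z,t)\mapsto(\overline z,-t)$ take every non-vertical half-space to $\{t>0\}$. So we may assume $\rho=t-\beta|z|^2$. Suppose $u\not\equiv0$. Then $u>0$ in $\Omega$.

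The key property of these domains is the existence of compactly supported contact vector fields pointing into them. We have
\begin{gather*}
X_j|\xi|^4=4(|z|^2x_j+ty_j),\qquad Y_j|\xi|^4=4(|z|^2y_j-tx_j),\\
X_j\rho=2y_j-2\beta x_j,\qquad Y_j\rho=-2x_j-2\beta y_j.
\end{gather*}
Hence
\[
\sum_j\left(X_j|\xi|^4\,Y_j\rho-Y_j|\xi|^4\,X_j\rho\right)=-8(|z|^4+\beta t|z|^2),
\]
which equals $-8|\xi|^4$ on $\partial\Omega$. For $\phi=\chi(|\xi|)$ it follows that
\begin{equation}\label{sign}
V_\phi\rho=\chi-\frac12|\xi|\chi'\quad\text{on }\partial\Omega.
\end{equation}
This is nonnegative if $\chi$ is nonnegative and nonincreasing. In particular, Lemma \ref{flux} shows that $\B(B_R)<\infty$ for every $R$.

We will prove that
\begin{equation}\label{univ}
\B(B_1)\leq C(m,q,\beta).
\end{equation}
Let $O=\Omega\cap B_{10}$. As $0\in\partial\Omega$, we have $\dist(\xi,\partial O)=d(\xi)\leq|\xi|$ on $\Omega\cap B_5$. If $q$ is critical, let $S$ and $\kappa$ be as in Lemma \ref{crit}. Otherwise put $S=\emptyset$ and $\kappa=1/8$, and use Lemma \ref{sub}. In both cases
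\begin{equation}\label{both}
u\leq C\dist(\cdot,S\cup\partial O)^{-2/(q-1)}.
\end{equation}

Let $1\leq r<r'\leq2$ and $\tau=r'-r$. Choose $\chi$ nonincreasing, equal to $1$ on $[0,r+\tau/4]$ and to $0$ on $[r+\tau/2,\infty)$, so that $\phi=\chi(|\xi|)$ satisfies $|\nabla_b^2\phi|\leq C\tau^{-2}$.

We modify $\phi$ so that the bubbles do not contribute to Lemma \ref{flux}. By (\ref{c2}), the balls $B(p,\kappa d(p)/2)$ with $p\in S\cap B_5$ are disjoint. Let $\psi_p$ be a standard cutoff supported in this ball and equal to $1$ on $B(p,\kappa d(p)/4)$. Put
\[
\ell_p(\xi)=\phi(p)+\langle\nabla_b\phi(p),z-z_p\rangle,\qquad\widetilde\phi=\phi-\sum_{p\in S\cap B_5}\psi_p\,(\phi-\ell_p).
\]
Integrating along horizontal curves from $p$ gives
\[
|\nabla_b(\phi-\ell_p)|\leq C\tau^{-2}d(\cdot,p),\qquad|\phi-\ell_p|\leq C\tau^{-2}d(\cdot,p)^2.
\]
Hence $|\nabla_b^2\widetilde\phi|\leq C\tau^{-2}$. Moreover $\widetilde\phi=\phi$ near $\partial\Omega$, and $\nabla_b^2\widetilde\phi=\nabla_b^2\ell_p=0$ on $B(p,\kappa d(p)/4)$. Let $G=\{\xi\in\Omega:\nabla_b^2\widetilde\phi(\xi)\neq0\}$. By (\ref{sign}) and Lemma \ref{flux},
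\begin{equation}\label{first}
\B(B_r)\leq C\tau^{-2}\int_Ge(u).
\end{equation}

We check that Lemma \ref{layer} applies to $G$. The term belonging to $p$ vanishes unless its ball meets $\operatorname{supp}\phi$, and on that ball $d(p)\leq2d(\xi)$. So every $\xi\in G$ satisfies
\[
|\xi|\leq r+\frac\tau2+\frac{d(\xi)}4,
\]
and in particular $|\xi|<3$. If $p\in S$ and $d(\xi,p)\leq d(\xi)/2$, then $p\in B_5$ and $d(p)\geq d(\xi)/2$. In that case $d(\xi,p)\geq\kappa d(p)/4\geq\kappa d(\xi)/8$. Thus $\dist(\xi,S)\geq\kappa d(\xi)/8$ on $G$, and (\ref{both}) gives (\ref{good}) with $\varepsilon=\kappa/64$. Finally, if $\delta\leq\tau/20$ and $d(\xi)<\delta$, then $B(\xi,9d(\xi))\subset B_{r'}$.

Apply Lemma \ref{layer} with $U=B_{r'}$ and $\delta=\theta\tau^2$, where $\theta$ is a small constant. Combined with (\ref{first}) it gives
\[
\B(B_r)\leq\frac12\B(B_{r'})+C(r'-r)^{-2-2N}.
\]
Iterate this along $r_k=2-\gamma^k$, where $\gamma<1$ and $\gamma^{2+2N}>1/2$. Since $\B(B_2)<\infty$, we obtain (\ref{univ}).

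The function $R^{2/(q-1)}u(R\cdot\xi)$ is another solution on $\Omega$, and $\rho$ is homogeneous of degree $2$. Applying (\ref{univ}) to it gives
\[
\B(B_R)\leq CR^{Q-4-4/(q-1)}\leq CR^{-2}\qquad(R\geq1).
\]
As $\B(B_R)$ is nondecreasing in $R$, it vanishes for all $R$. Now take $\zeta$ from Lemma \ref{barrier} at any point near the boundary. Lemma \ref{green} gives $\int_\Omega u^q\zeta\leq0$, which contradicts $u>0$.
\end{proof}

\section{Some open problems}

The main case left open is the vertical half-space $\{x_1>0\}$. There $V_\phi x_1=-\frac14Y_1\phi$, and the boundary is ruled by the integral lines of $Y_1$. A contact vector field points weakly inward only if $\phi$ is monotone along all these lines. No compactly supported field of this kind is transverse anywhere, so Lemma \ref{flux} gives no information. We do not know whether Theorem \ref{liouville} holds for this domain.

A vertical half-space is what one sees on blowing up at a noncharacteristic boundary point. Theorem \ref{apriori} avoids this question by using the global contact geometry of the boundary. It would be interesting to know whether the a priori bound can fail when the boundary is not convex.

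The proof of Lemma \ref{flux} uses nothing about $\Hm$ beyond its contact structure. It is therefore natural to expect that Theorem \ref{apriori} extends to compact pseudohermitian manifolds with convex boundary. A CR version of the Neumann uniqueness theorem in \cite{W}, with a sharp constant, appears to need a different idea.

\end{document}
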